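\documentclass[11pt]{article}
\usepackage{amssymb,amsthm,amsmath,fullpage,hyperref}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\DeclareMathOperator{\diam}{diam}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}

\begin{document}

\title{Euclidean distortion and unions of Euclidean spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that a metric space which is a union of $k$ sets, each isometric to a subset of Hilbert space, embeds into Hilbert space with distortion $O(\log k\cdot(\log\log k)^3)$. Distortion $\Omega(\log k)$ can be necessary even when the sets are single points, so this answers a question of Makarychev and Makarychev up to the iterated logarithm factor. The best previous bound was $O(k^{1.128}\log k)$. The same improvement follows for the extension of Hilbert space valued Lipschitz maps on such unions.
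\end{abstract}

\section{Introduction}

A theorem of Bourgain~\cite{Bourgain85} says that any metric space with $k$ points embeds into $L_2$ with distortion $O(\log k)$, and expander graphs show that this cannot be improved~\cite{LLR95,AR98}. A single point is the simplest Euclidean space. One may therefore ask whether the quantity that matters in Bourgain's theorem is the number of points, or only the number of Euclidean parts from which the space is assembled. The parts may be infinite and of any dimension, and the distances between different parts are subject only to the triangle inequality.

It is not obvious that the distortion is bounded even when there are two parts. This was asked by Naor and proved by K.~Makarychev and Y.~Makarychev~\cite{MM16}. Iterating their theorem gives distortion $2^{O(k)}$ for $k$ parts. Very recently, Chakarov, Mahabadi, Y.~Makarychev and Vakilian~\cite{CMMV26} reduced this to $O(k^{1.128}\log k)$, which still leaves an exponential gap from the lower bound.

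Let us fix terminology. The {\em Euclidean distortion} $c_2(X)$ of a metric space $(X,d)$ is the least $D$ for which some $F:X\to L_2$ satisfies
\begin{equation}\label{eq:F}
d(x,y)\le\|F(x)-F(y)\|_2\le D\cdot d(x,y)\qquad\text{for all }x,y\in X.
\end{equation}
A subset of $X$ is {\em Euclidean} if it is isometric to a subset of $L_2$. The following problem was posed in~\cite[Question~6]{MM16}; we give it in our own words.

\medskip
{\em How large can $c_2(X)$ be if $X$ is a union of $k$ Euclidean subsets?}
\medskip

\noindent We determine the answer up to a power of $\log\log k$.

\begin{theorem}\label{thm:main}
Let $k\ge3$, and let $(X,d)$ be a metric space which is a union of $k$ Euclidean subsets. Then
$$
c_2(X)=O\left(\log k\cdot(\log\log k)^3\right).
$$
\end{theorem}

\medskip\noindent{\bf Related work.}
The closest earlier work is~\cite{CMMV26}. Besides the bound quoted above, it obtains distortion $O(\log k)$ under the extra hypothesis that each part stays Euclidean when any two points of $X$ are added to it. It obtains $O(k^{0.895}\log k)$ when this is assumed for one added point. In general it bounds $c_2(X)$ by $O(\log k)$ times a Lipschitz extension constant, which is estimated through the quadratic energy of graph sparsifiers. It also shows that this constant can be $\Omega(\sqrt{\log k})$, so that reduction alone cannot give a bound below $(\log k)^{3/2}$. Our argument also works with quadratic energies, but it bounds the distortion directly. Unions of two ultrametrics were treated by Mendel and Naor~\cite{MN13}. For other ways of passing from embeddings of subsets to an embedding of the whole space, see~\cite{ALNRRV12,CMM10}.

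Our starting point is the method by which Arora, Lee and Naor~\cite{ALN08} embedded $n$-point metrics of negative type into $L_2$ with distortion $O(\sqrt{\log n}\cdot\log\log n)$. They localize to the clusters of a padded random partition, so that the cost of each scale depends only on the local volume growth. As in the measured descent technique of~\cite{KLMN05}, these costs telescope. We apply this scheme with the number of parts meeting a ball in place of its volume, and we use it to glue inequalities instead of maps.

\subsection{Application: Lipschitz extension}

Kirszbraun's theorem~\cite{Kirszbraun34} states that a Lipschitz map from a subset of one Hilbert space into another extends to the whole space with the same Lipschitz constant. On a union of $k$ Euclidean sets some loss is unavoidable. For maps defined on one of the parts, the worst-case loss was shown in~\cite{CMMV26} to lie between $\Omega(\sqrt{\log k})$ and $O(k^{1.128})$. Theorem~\ref{thm:main} narrows this to a polylogarithmic range.

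\begin{theorem}\label{thm:extension}
Let $X$ be as in Theorem~\ref{thm:main} and let $A\subseteq X$. Every Lipschitz map $f:A\to L_2$ has an extension $\tilde f:X\to L_2$ with
$$
\|\tilde f\|_{\Lip}=O\left(\log k\cdot(\log\log k)^3\right)\|f\|_{\Lip}.
$$
\end{theorem}

\bigskip\noindent{\bf Structure of the paper:}
Section~\ref{sec:overview} describes the argument informally. Section~\ref{sec:charts} constructs the local Euclidean structures and the random partitions that we need. Section~\ref{sec:proof} contains the proof of Theorem~\ref{thm:main}, and Section~\ref{sec:extension} that of Theorem~\ref{thm:extension}. Some remaining questions are collected in Section~\ref{sec:conclude}.

\section{Overview of the proof of Theorem~\ref{thm:main}}\label{sec:overview}

\noindent{\bf Remarks on notation.}
The notation $A\lesssim B$ means that $A\le cB$ for a universal constant $c$. Logarithms are natural unless a base is shown. The letter $e$ always denotes an unordered pair $\{x,y\}$ of distinct points of $X$. We write $d_e=d(x,y)$, and $|\nabla f|_e=\|f(x)-f(y)\|_2$ when $f$ takes values in a Hilbert space. A {\em kernel} is a symmetric real function on $X\times X$ which vanishes on the diagonal, such as $d^2$ or $|\nabla f|^2$. We call the Euclidean sets $U_1,\ldots,U_k$ covering $X$ the {\em pieces}.

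\medskip
It is enough to treat finite $X$. By duality, we must show that if weights $p_e,q_e\ge0$ satisfy
\begin{equation}\label{eq:poincare}
\sum_e q_e|\nabla f|_e^2\le\sum_e p_e|\nabla f|_e^2\qquad\text{for every }f:X\to L_2,
\end{equation}
then the same inequality holds, with a controlled loss, when $|\nabla f|$ is replaced by $d$. In other words, regard $X$ as an electrical network with conductances $p_e+tq_e$. Its energy is nonnegative for all $t\ge-1$, and we want to show that $\sum_e(p_e+tq_e)d_e^2$ cannot be negative unless $t$ is very close to $0$ or smaller than some threshold that we can quantify. Concretely, we will bound this sum from below at one small negative value of $t$.

Near a piece, the metric $d$ is approximated by a Euclidean one, which we call a {\em chart}. We build a random hierarchy of partitions of $X$ in which every cluster lies near one piece, and so comes with a chart. The direct way to proceed would be to cut off the charts and take their direct sum. However, a point typically meets about $\log k$ different charts as the scale varies, and the direct sum pays for all of them.

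Instead, we eliminate the interiors of the clusters from the network, one level at a time, as in nested dissection~\cite{George73}. Each elimination removes a positive semidefinite form supported in one cluster, and such a form is nonnegative on the chart of that cluster. Summing gives
$$
\sum_e(p_e+tq_e)d_e^2+z(t)\ge0,
$$
where $z(t)$ collects the errors made in passing from one chart to the next. This step loses nothing, whatever the number of levels.

To bound the errors we use an embedding $F$ with the unknown optimal distortion $D$, and we normalize so that $\sum_ep_ed_e^2=1$. When $t\ge0$, the eliminated networks have nonnegative conductances. We may then replace an error by a larger Euclidean kernel and estimate its energy with a test function. The test functions are those of the localization lemma of~\cite{ALN08}, namely a padding function multiplied by a truncation of $F$. The expected cost of a scale is proportional to the logarithm of a ratio of two counts of pieces, and the total is $O(D\log D\cdot\log k)$.

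When $t<0$, the eliminated networks have conductances of both signs, and this comparison fails. But $z$ is analytic in $t$, and on a complex disc of constant radius it obeys the crude bound $O(D^2\log k)$ in expectation. It is therefore close to a polynomial of degree $O(\log D)$, and its bound for $t\ge0$ persists down to $t\approx-1/(\log D)^2$. This yields $D^2\lesssim D(\log D)^3\log k$, which is the theorem. The idea of exploiting the analytic dependence of an effective conductance on a parameter is borrowed from the theory of composite materials~\cite{Bergman78,GP83}.

\section{Charts and random partitions}\label{sec:charts}

In this section $X$ is finite, the pieces $U_a$ are nonempty and disjoint, and there are at most $k$ of them. We fix a map $F$ satisfying~\eqref{eq:F}, and put
$$
u=|\nabla F|,\qquad\text{so that}\qquad d\le u\le Dd.
$$
We will use the following form of semidefinite duality; see~\cite[Corollary~3.5]{LLR95} or~\cite[Section~15.5]{Mat02}.

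\begin{fact}\label{fact:duality}
Let $\Lambda\ge1$. Suppose that $\sum_eq_ed_e^2\le\Lambda^2\sum_ep_ed_e^2$ for all weights $p_e,q_e\ge0$ which satisfy~\eqref{eq:poincare}. Then $c_2(X)\le\Lambda$.
\end{fact}

The next lemma is the only place where the pieces are assumed to be Euclidean. As in~\cite{MM16}, Kirszbraun's theorem is used to regularize a nearest point map.

\begin{lemma}[Charts]\label{lem:charts}
For every piece $U_a$ there is a map $F_a:X\to L_2$ whose kernel $K_a=|\nabla F_a|^2$ satisfies $K_a\le3u^2$. Moreover, if $R\ge0$ and both points of $e$ are within distance $R$ of $U_a$, then
$$
|K_a(e)-d_e^2|\le15\min\{u_e^2,\,Ru_e\}.
$$
\end{lemma}

\begin{proof}
Let $r(x)=d(x,U_a)$. Let $\pi(x)\in L_2$ be the image, under a fixed isometric embedding of $U_a$, of a point of $U_a$ nearest to $x$. For $e=\{x,y\}$ we have
\begin{equation}\label{eq:pi}
\big||\nabla\pi|_e-d_e\big|\le r(x)+r(y).
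\end{equation}
Let $\{\mathbf b_x\}_{x\in X}$ be the standard basis of $\ell_2(X)$, and put $\tilde x=(F(x),r(x)\mathbf b_x)\in L_2\oplus\ell_2(X)$. Since $d\le u$,
$$
|\nabla\pi|_e^2\le3\left(u_e^2+r(x)^2+r(y)^2\right)=3\|\tilde x-\tilde y\|_2^2.
$$
By Kirszbraun's theorem there is a $\sqrt3$-Lipschitz map $T:L_2\oplus\ell_2(X)\to L_2$ with $T(\tilde x)=\pi(x)$ for all $x\in X$. Define $F_a(x)=T(F(x),0)$. Then $|\nabla F_a|\le\sqrt3\,u$, so $K_a\le3u^2$ and $|K_a-d^2|\le3u^2$.

Also $\|F_a(x)-\pi(x)\|_2\le\sqrt3\,r(x)$. If $r(x),r(y)\le R$, then~\eqref{eq:pi} gives $\big||\nabla F_a|_e-d_e\big|\le2(1+\sqrt3)R$. Multiplying by $|\nabla F_a|_e+d_e\le(1+\sqrt3)u_e$ finishes the proof.
\end{proof}

\subsection{Padded partitions relative to the pieces}

We use the random partitions of~\cite{CKR01,FRT04}, with the pieces as centers. Fix integers $i_0<i_1$ such that $2^{i_0+1}$ is smaller than every nonzero distance in $X$ and $2^{i_1}\ge\diam(X)$. Choose a uniformly random order of the pieces and, independently, a uniform $\beta\in[1,2]$. For $i_0\le i\le i_1$, let $a_i(x)$ be the index of the first piece within distance $\beta2^i$ of $x$. Let $P_i$ be the partition of $X$ in which $x$ and $y$ lie in the same cluster exactly when $a_j(x)=a_j(y)$ for all $i\le j\le i_1$.

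These partitions are nested, $P_{i_1}=\{X\}$, and $a_{i_0}(x)$ is the index of the piece containing $x$. Write $P_i(x)$ for the cluster of $x$, and let
$$
\delta_i(x)=d\big(x,X\setminus P_i(x)\big),
$$
with $\delta_i(x)=\infty$ if $P_i(x)=X$.

\begin{lemma}[Padding]\label{lem:padding}
For every $x\in X$ there are nonrandom numbers $g_i(x)\ge0$ with $\sum_ig_i(x)\le6\log k$ such that, for $i_0\le i<i_1$:
\begin{enumerate}
\item $\Pr[\delta_i(x)\le\rho]\le2\rho\,2^{-i}g_i(x)$ whenever $0<\rho\le2^{i-1}$.
\item $\Pr[a_i(x)\ne a_{i+1}(x)]\le g_i(x)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $n(r)\in[1,k]$ be the number of pieces within distance $r$ of $x$, and set
$$
h_j=\log\frac{n(2^{j+2})}{n(2^{j-1})},\qquad g_i(x)=\sum_{j\ge i}2^{i-j}h_j.
$$
The sum $\sum_jh_j$ telescopes to at most $3\log k$, so $\sum_ig_i(x)\le6\log k$.

List the pieces by their distances $r_1\le r_2\le\cdots$ from $x$. Fix $j\ge i$ and put $R=\beta2^j$. Suppose that, in the random order, the first piece within distance $R+\rho$ of $x$ is the $m$th one on our list. If $r_m\le R-\rho$, then $a_j$ is constant on the closed ball $B(x,\rho)$. Otherwise $R-\rho<r_m\le R+\rho$, and the $m$th piece precedes the $m-1$ pieces listed before it. For a given $m$, this has probability at most $2\rho\,2^{-j}/m$, and it is possible only if $n(2^{j-1})<m\le n(2^{j+2})$.

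Summing over $m$, we see that $a_j$ is nonconstant on $B(x,\rho)$ with probability at most $2\rho\,2^{-j}h_j$. Summing over $j\ge i$ proves (1). For (2), condition on $\beta$. The probability in question is then $1-n(\beta2^i)/n(\beta2^{i+1})\le h_i$.
\end{proof}

From now on a cluster is always considered together with its level. A cluster $C\in P_i$ has a chart $K_C=K_a$, where $a$ is the common value of $a_i$ on $C$. If $i<i_1$, it also has a parent $C^+\in P_{i+1}$. We call $C$ a {\em switch} if $a_i\ne a_{i+1}$ on $C$; otherwise $K_{C^+}=K_C$. For a pair $e$, let $C(e)$ be the cluster of lowest level which contains $e$. We say that $P_i$ {\em cuts} $e$ if no cluster of $P_i$ contains $e$.

All points of $C\in P_i$ lie within distance $2^{i+1}$ of the piece that defines $K_C$. Hence Lemma~\ref{lem:charts} gives
\begin{align}
|K_{C^+}-K_C|&\lesssim\min\{u^2,2^iu\}\quad\text{on }C\times C, &&\text{if }C\in P_i,\ i<i_1,\label{eq:switch}\\
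|K_{C(e)}(e)-d_e^2|&\lesssim\min\{u_e^2,2^iu_e\}, &&\text{if }C(e)\in P_{i+1},\ i\ge i_0.\label{eq:initial}
\end{align}
If $C(e)\in P_{i_0}$, then $e$ lies inside the piece of $C(e)$, and $K_{C(e)}(e)=d_e^2$.

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

We will show that an embedding whose distortion is much larger than the claimed bound can always be improved.

\begin{theorem}\label{thm:improve}
Let $k\ge3$ and $D\ge4$. Let $X$ be a finite metric space which is a union of at most $k$ Euclidean subsets. If $c_2(X)\le D$, then
$$
c_2(X)^2\lesssim D(\log D)^3\log k.
$$
\end{theorem}

To deduce Theorem~\ref{thm:main}, suppose first that $X$ is finite and that $D=c_2(X)\ge4$. Theorem~\ref{thm:improve} gives $D\lesssim(\log D)^3\log k$. This implies $D\lesssim(\log k)^2$, hence $\log D\lesssim\log\log k$, hence $D\lesssim\log k\cdot(\log\log k)^3$. An infinite union of $k$ Euclidean sets is separable, and a separable metric space embeds into $L_2$ with a given distortion as soon as all of its finite subsets do~\cite[Lemma~2.9]{MM16}.

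\medskip
The rest of the section proves Theorem~\ref{thm:improve}. We may take the pieces to be nonempty and disjoint, and we keep the notation of Section~\ref{sec:charts}. Fix weights satisfying~\eqref{eq:poincare}. Increasing $p$ preserves~\eqref{eq:poincare}, so by continuity and scaling we may assume that $p_e>0$ for all $e$ and that $\sum_ep_ed_e^2=1$. By Fact~\ref{fact:duality}, our task is to show that
$$
S:=\sum_eq_ed_e^2\lesssim D(\log D)^3\log k.
$$
Put $c_e=p_e+q_e$, and choose a point $x_e\in e$ for every pair $e$. Applying~\eqref{eq:poincare} to $F$ gives
\begin{equation}\label{eq:energy}
\sum_ec_eu_e^2\le2D^2.
\end{equation}
If $e$ is contained in a switch of level $i$, then $a_i(x_e)\ne a_{i+1}(x_e)$. So Lemma~\ref{lem:padding}(2) and~\eqref{eq:energy} give
\begin{equation}\label{eq:switches}
\E\sum_{C\text{ a switch}}\ \sum_{e\subseteq C}c_eu_e^2\le12D^2\log k.
\end{equation}

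We now subdivide the network, so that a cluster can be detached from the rest without fixing the values at any of its points. For every pair $e$ and every $x\in e$, introduce a new vertex $(e,x)$, called a {\em port at $x$}. For nonempty $C\subseteq X$, let $V_C$ consist of the points of $C$ and the ports at these points. The {\em boundary} $\partial C$ is the set of ports $(e,x)$ with $x\in C$ and $e\not\subseteq C$. For a real or Hilbert space valued function $f$ on $V_C$, define
\begin{equation}\label{eq:network}
\cE_t^C(f)=\sum_{x\in C}\sum_{e\ni x}c_e\|f(x)-f(e,x)\|_2^2+\sum_{e=\{x,y\}\subseteq C}(p_e+tq_e)\|f(e,x)-f(e,y)\|_2^2.
\end{equation}
Write $\cE_t^C=\cE_0^C+t\cD^C$. Both $\cE_0^C$ and $\cD^C$ are nonnegative forms.

\begin{claim}\label{claim:positive}
If $f$ vanishes on $\partial C$, then $\cD^C(f)\le9\,\cE_0^C(f)$.
\end{claim}

\begin{proof}
Extending $f$ by zero to $V_X$ changes neither side, so we may assume that $C=X$. For $e=\{x,y\}$, put
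$$
A_e=\|f(x)-f(e,x)\|_2^2+\|f(y)-f(e,y)\|_2^2,\qquad B_e=\|f(e,x)-f(e,y)\|_2^2.
$$
Then $B_e\le3(A_e+|\nabla f|_e^2)$ and $|\nabla f|_e^2\le3(A_e+B_e)$. By~\eqref{eq:poincare},
$$
\sum_eq_eB_e\le3\sum_eq_eA_e+3\sum_ep_e|\nabla f|_e^2\le9\sum_e(c_eA_e+p_eB_e).\qedhere
$$
\end{proof}

Suppose that $C\ne X$. Every point of $C$ is then joined to a boundary port by a positive conductance, so $\cE_0^C$ is positive definite on the functions that vanish on $\partial C$. By Claim~\ref{claim:positive}, the same is true of $\cE_t^C$ for $t>-\frac19$. For such $t$, the minimum of $\cE_t^C$ over the real functions with boundary values $h:\partial C\to\mathbb R$ is a quadratic form in $h$, namely a Schur complement. It is unchanged when a constant is added to $h$, so it can be written as
$$
\sum_{\{v,w\}\subseteq\partial C}\omega_{vw}^C(t)\,(h(v)-h(w))^2.
$$
The coefficients $\omega_{vw}^C$ are rational functions of $t$. By Claim~\ref{claim:positive}, they have no poles in the complex disc $|t|<\frac19$. They are nonnegative for $t\ge0$, since eliminating a vertex from a network with nonnegative conductances leaves such a network (the star--mesh transformation).

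For a kernel $K$, define
$$
Q_C^t[K]=\sum_{\{v,w\}\subseteq\partial C}\omega_{vw}^C(t)\,K(\bar v,\bar w),
$$
where $\bar v\in C$ is the point at which the port $v$ sits. We set $Q_X^t=0$. Thus $Q_C^t[K]$ is linear in $K$, depends only on the values of $K$ on $C\times C$, and is monotone in $K$ when $t\ge0$. Working one coordinate at a time, we obtain for every $G:X\to L_2$ and every real $t>-\frac19$,
\begin{equation}\label{eq:dirichlet}
Q_C^t\big[|\nabla G|^2\big]=\min\left\{\cE_t^C(f):\ f(v)=G(\bar v)\text{ for all }v\in\partial C\right\}.
\end{equation}
This holds for $C=X$ as well, because $\cE_t^X\ge0$. The function that equals $G(x)$ at each $x\in C$ and at all the ports at $x$ is admissible in~\eqref{eq:dirichlet}, so
\begin{equation}\label{eq:trivial}
Q_C^t\big[|\nabla G|^2\big]\le\sum_{e\subseteq C}(p_e+tq_e)|\nabla G|_e^2.
\end{equation}

The total error caused by the charts is the random rational function
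\begin{equation}\label{eq:z}
z(t)=\sum_e(p_e+tq_e)\big(K_{C(e)}(e)-d_e^2\big)+\sum_{i=i_0}^{i_1-1}\sum_{C\in P_i}Q_C^t[K_{C^+}-K_C].
\end{equation}
Only switches contribute to the double sum.

\begin{lemma}[Gluing the levels]\label{lem:gluing}
For every outcome of the partitions and every real $t>-\frac19$,
$$
1+tS+z(t)\ge0.
$$
\end{lemma}

\begin{proof}
We claim that every cluster $C$ satisfies
\begin{equation}\label{eq:step}
Q_C^t[K_C]\le\sum_{B:\,B^+=C}Q_B^t[K_C]+\sum_{e:\,C(e)=C}(p_e+tq_e)K_C(e).
\end{equation}
At level $i_0$ there are no children, and this is~\eqref{eq:trivial}. At a higher level, write $K_C=|\nabla F_a|^2$. The sets $V_B$, for the children $B$ of $C$, partition $V_C$. Let $f$ be the function which on each $V_B$ is a minimizer in~\eqref{eq:dirichlet} for $G=F_a$. Since $\partial C\subseteq\bigcup_B\partial B$, the function $f$ is admissible for $C$.

The terms of $\cE_t^C(f)$ which belong to no $\cE_t^B(f)$ are the terms of the second sum in~\eqref{eq:network} with $C(e)=C$. Both ports of such a pair are boundary ports of children, so its term equals $(p_e+tq_e)K_C(e)$. Thus $\cE_t^C(f)$ is the right-hand side of~\eqref{eq:step}, and the claim follows.

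Now sum~\eqref{eq:step} over all clusters of all levels. Since $Q_X^t=0$, we get
$$
0\le\sum_e(p_e+tq_e)K_{C(e)}(e)+\sum_{i=i_0}^{i_1-1}\sum_{C\in P_i}Q_C^t[K_{C^+}-K_C]=1+tS+z(t).\qedhere
$$
\end{proof}

We need two estimates on $z$. The first is crude, but it is valid for complex $t$.

\begin{lemma}[Complex parameters]\label{lem:complex}
If $t\in\mathbb C$ and $|t|\le\frac1{18}$, then $\E|z(t)|\lesssim D^2\log k$.
\end{lemma}

\begin{proof}
We first show that for every nonempty $C\subseteq X$ and every $G:X\to L_2$,
\begin{equation}\label{eq:complex}
\left|Q_C^t\big[|\nabla G|^2\big]\right|\le5W,\qquad\text{where }W=\sum_{e\subseteq C}c_e|\nabla G|_e^2.
\end{equation}
We may assume that $C\ne X$ and that $G$ is real valued. We drop the superscript $C$ and use the same letters for the associated bilinear forms. Let $f$ equal $G(x)$ at each $x\in C$ and at the ports at $x$, so that $\cE_0(f)+\cD(f)=W$.

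Choose an $\cE_0$-orthonormal basis $\{\psi_m\}$ of the functions vanishing on $\partial C$ which is also orthogonal for $\cD$. By Claim~\ref{claim:positive}, $\lambda_m:=\cD(\psi_m)\in[0,9]$. Minimizing $\cE_t(f+\sum_ms_m\psi_m)$ over the coefficients $s_m$ gives
$$
Q_C^t\big[|\nabla G|^2\big]=\cE_0(f)+t\cD(f)-\sum_m\frac{\big(\cE_0(f,\psi_m)+t\cD(f,\psi_m)\big)^2}{1+t\lambda_m}.
$$
This holds for real $t>-\frac19$, and therefore as an identity of rational functions. By Bessel's inequality,
$$
\sum_m\cE_0(f,\psi_m)^2\le\cE_0(f),\qquad\sum_m\cD(f,\psi_m)^2\le9\,\cD(f).
$$
When $|t|\le\frac1{18}$ we have $|1+t\lambda_m|\ge\frac12$. The sum over $m$ thus has modulus at most $4\cE_0(f)+36|t|^2\cD(f)\le4W$, which proves~\eqref{eq:complex}.

Every chart is at most $3u^2$. Hence the first sum in~\eqref{eq:z} has modulus $O(D^2)$, by~\eqref{eq:energy}. For the double sum, apply~\eqref{eq:complex} to $K_{C^+}$ and to $K_C$ for each switch $C$, and use~\eqref{eq:switches}.
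\end{proof}

The second estimate saves a factor of nearly $D$, but it requires $t\ge0$. It rests on the following analogue of the localization lemma of~\cite{ALN08}. For $i_0\le i<i_1$, $\ell>0$ and $t\in[0,1]$, put
$$
Y_i(\ell)=\sum_{C\in P_i}Q_C^t\big[\min\{u,\ell\}^2\big]+\sum_{e\text{ cut by }P_i}c_e\min\{u_e,\ell\}^2.
$$

\begin{lemma}[Localization]\label{lem:localization}
If $t\in[0,1]$ and $m\ge0$ is an integer with $2^m\le D/4$, then
$$
\sum_{i=i_0}^{i_1-1}2^{-m}\,\E\,Y_i(2^{m+i})\lesssim D\log k.
$$
\end{lemma}

\begin{proof}
Fix $i$, and put $\ell=2^{m+i}$ and $\rho=\ell/D\le2^{i-2}$. The Gaussian kernel is positive definite, so there is a map $G:X\to L_2$ with $\langle G(x),G(y)\rangle=\ell^2\exp(-u(x,y)^2/2\ell^2)$. This is a version of the truncation in~\cite[Lemma~5.2]{MN04}. It satisfies
$$
\|G(x)\|_2=\ell,\qquad\tfrac12\min\{u,\ell\}^2\le|\nabla G|^2\le u^2.
$$
Define $\varphi(x)=\min\{1,\delta_i(x)/\rho\}$. Let $\Phi(x)\in\ell_2(P_i)$ be $\varphi(x)$ times the basis vector indexed by $P_i(x)$. For $e=\{x,y\}$, the quantity $|\nabla\Phi|_e^2$ equals $\varphi(x)^2+\varphi(y)^2$ if $P_i$ cuts $e$, and it equals $(\varphi(x)-\varphi(y))^2$ otherwise.

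For $C\in P_i$, consider the function on $V_C$ which equals $G(x)$ at the boundary ports at $x$, and $(1-\varphi(x))G(x)$ at $x$ and at its other ports. It is admissible in~\eqref{eq:dirichlet}. In the first sum of~\eqref{eq:network}, a boundary port $(e,x)$ contributes $c_e\ell^2\varphi(x)^2$, and the other ports contribute nothing. In the second sum, a pair $e\subseteq C$ contributes at most
$$
c_e\Big(\big(1-\varphi(x_e)\big)u_e+\ell|\nabla\Phi|_e\Big)^2.
$$
By monotonicity, $Q_C^t[\min\{u,\ell\}^2]$ is at most twice the total of these contributions. Next, if $P_i$ cuts $e$, then either $\delta_i(x_e)<\rho$ or $|\nabla\Phi|_e\ge1$. In both cases
$$
\min\{u_e,\ell\}^2\le u_e^2\,\mathbf 1_{\{\delta_i(x_e)<\rho\}}+\ell^2|\nabla\Phi|_e^2.
$$
We add these bounds. We then apply~\eqref{eq:poincare} to $\Phi$, which lets us replace $c_e$ by $2p_e$ in the terms that involve $\Phi$. The result is
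\begin{equation}\label{eq:Y}
Y_i(\ell)\lesssim\sum_ec_eu_e^2\,\mathbf 1_{\{\delta_i(x_e)<\rho\}}+\ell^2\sum_ep_e|\nabla\Phi|_e^2.
\end{equation}

By Lemma~\ref{lem:padding}(1), $2^{-m}\Pr[\delta_i(x_e)<\rho]\le2g_i(x_e)/D$. Summing over $i$ and using~\eqref{eq:energy}, we see that the first term of~\eqref{eq:Y} contributes $O(D\log k)$ to the sum in the lemma.

For the second term, fix $e$. We claim that
\begin{equation}\label{eq:Phi}
|\nabla\Phi|_e^2\le2\min\left\{1,\frac{d_e^2}{\rho^2}\right\}\cdot\mathbf 1_{\{\delta_i(x_e)\le\rho+d_e\}}.
\end{equation}
Indeed, $\varphi$ takes values in $[0,1]$ and is $(1/\rho)$-Lipschitz on each cluster. If $e$ is cut, then $\varphi\le d_e/\rho$ at both of its points. If $\delta_i(x_e)>\rho+d_e$, then $e$ is not cut and $\varphi=1$ at both of its points.

Suppose that $2^i\ge4d_e$. Then $\rho+d_e\le2^{i-1}$, so Lemma~\ref{lem:padding}(1) applies to the event in~\eqref{eq:Phi}. Since $2^{-m}\ell^2=2^i\ell$ and $(\rho+d_e)\min\{1,d_e^2/\rho^2\}\le2d_e^2/\rho$, we obtain
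$$
2^{-m}\ell^2\,\E|\nabla\Phi|_e^2\le\frac{8\ell}{\rho}\,d_e^2\,g_i(x_e)=8D\,d_e^2\,g_i(x_e).
$$
These levels contribute $O(Dd_e^2\log k)$ in total. For the levels with $2^i<4d_e$, we use $2^{-m}\ell^2|\nabla\Phi|_e^2\le2^{m+1}4^i$, and the geometric series sums to $O(2^md_e^2)=O(Dd_e^2)$. Multiplying by $p_e$ and using $\sum_ep_ed_e^2=1$ completes the proof.
\end{proof}

\begin{lemma}[Nonnegative parameters]\label{lem:real}
If $t\in[0,1]$, then $\E|z(t)|\lesssim D\log D\cdot\log k$.
\end{lemma}

\begin{proof}
Let $M\ge0$ be the largest integer with $2^M\le D/4$. For all $v\ge0$ and $s>0$,
\begin{equation}\label{eq:dyadic}
\min\{v^2,sv\}\le2\sum_{m=0}^M2^{-m}\min\{v,2^ms\}^2+\frac{4v^2}{D}.
\end{equation}
To check this, use the term $m=0$ if $v\le s$, the term $m$ if $2^ms\le v<2^{m+1}s$ with $m\le M$, and the last term if $v\ge2^{M+1}s$.

Insert~\eqref{eq:dyadic}, with $s=2^i$, into~\eqref{eq:switch} and~\eqref{eq:initial}. Recall that $Q_C^t$ is monotone, and that a pair with $C(e)\in P_{i+1}$ is cut by $P_i$. Therefore
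$$
|z(t)|\lesssim\sum_{m=0}^M\sum_{i=i_0}^{i_1-1}2^{-m}Y_i(2^{m+i})+\frac1D\left(\sum_ec_eu_e^2+\sum_{C\text{ a switch}}Q_C^t[u^2]\right).
$$
By Lemma~\ref{lem:localization}, the first term has expectation $O((M+1)D\log k)$. By~\eqref{eq:energy}, \eqref{eq:trivial} and~\eqref{eq:switches}, the second has expectation $O(D\log k)$.
\end{proof}

It remains to carry this bound a short distance to the left of the origin.

\begin{claim}[Extrapolation]\label{claim:extrapolation}
Let $T>0$ and let $n\ge1$ be an integer. Let $Z$ be analytic in a neighborhood of the disc $|t|\le2T$ and real for real $t$. Suppose that $|Z|\le A$ on this disc and $|Z|\le B$ on $[0,T]$. Then
$$
|Z(-T/n^2)|\le4B+5\cdot2^{-n}A.
$$
\end{claim}

\begin{proof}
Let $Z_n$ be the Taylor polynomial of $Z$ of degree $n$ at the origin. By Cauchy's estimates, $|Z-Z_n|\le2^{-n}A$ for $|t|\le T$. In particular, $|Z_n|\le B+2^{-n}A$ on $[0,T]$.

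We use the extremal property of the Chebyshev polynomials~\cite{Rivlin90}: a real polynomial of degree at most $n$ which is bounded by $1$ on $[-1,1]$ has modulus at most $\cosh(n\operatorname{arccosh}|s|)$ at every real $s$ with $|s|\ge1$. The affine map from $[0,T]$ onto $[-1,1]$ sends $-T/n^2$ to $-(1+2/n^2)$, and $\operatorname{arccosh}(1+2/n^2)\le2/n$. Since $\cosh2<4$, we get $|Z_n(-T/n^2)|\le4(B+2^{-n}A)$. Adding the error $|Z-Z_n|$ proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:improve}]
Let $Z(t)=\E z(t)$. The maps $a_i$ have finitely many outcomes, so $Z$ is a real rational function with no poles in the disc $|t|<\frac19$. Take $T=\frac1{36}$ and $n=\lceil\log_2D\rceil$. By Lemmas~\ref{lem:complex} and~\ref{lem:real}, Claim~\ref{claim:extrapolation} applies with $A\lesssim D^2\log k$ and $B\lesssim D\log D\cdot\log k$. It gives
$$
|Z(-T/n^2)|\lesssim D\log D\cdot\log k.
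$$
Taking expectations in Lemma~\ref{lem:gluing} at $t=-T/n^2$, we find that
$$
\frac{S}{36n^2}\le1+Z(-T/n^2)\lesssim D\log D\cdot\log k.
$$
Hence $S\lesssim D(\log D)^3\log k$, and Fact~\ref{fact:duality} yields the theorem.
\end{proof}

\section{Lipschitz extension}\label{sec:extension}

\begin{proof}[Proof of Theorem~\ref{thm:extension}]
By Theorem~\ref{thm:main}, there is a map $F$ satisfying~\eqref{eq:F} with $D=O(\log k\cdot(\log\log k)^3)$. Since $F$ does not contract distances, the map $f\circ F^{-1}:F(A)\to L_2$ has Lipschitz constant at most $\|f\|_{\Lip}$. Extend it to $g:L_2\to L_2$ by Kirszbraun's theorem, and put $\tilde f=g\circ F$. Then $\tilde f$ agrees with $f$ on $A$, and $\|\tilde f\|_{\Lip}\le D\|f\|_{\Lip}$.
\end{proof}

Our proof of Theorem~\ref{thm:main} goes through duality and does not exhibit the embedding. For finite $X$, however, an embedding of nearly optimal distortion can be computed in time polynomial in the input size by semidefinite programming~\cite{LLR95}. That algorithm needs only the distances in $X$, so the pieces do not have to be known.

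\section{Concluding remarks}\label{sec:conclude}

\begin{itemize}
\item We have not shown that $c_2(X)=O(\log k)$, and we do not know whether this is true. One factor of $\log\log k$ in Theorem~\ref{thm:main} comes from the sum over the truncation lengths in~\eqref{eq:dyadic}. The other two come from Claim~\ref{claim:extrapolation}. Chebyshev polynomials show that a bound on $[0,T]$ cannot in general be carried further than a distance of order $T/n^2$ with constant loss. Removing these two factors would therefore require more information about $z$ than its size.

\item The proof relies on the pieces being isometric to subsets of $L_2$. If they only embed with distortion $2$, then a change of chart may cause an error proportional to $u^2$ even at large distances, and~\eqref{eq:switch} fails. Bounds polynomial in $k$ for this setting are given in~\cite{CMMV26}. We leave open whether a polylogarithmic bound holds there.

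\item The best constant in Theorem~\ref{thm:extension} is now known to lie between $\Omega(\sqrt{\log k})$, by~\cite{CMMV26}, and $O(\log k\cdot(\log\log k)^3)$. It would be interesting to find the correct power of $\log k$.
\end{itemize}

\end{document}
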